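\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\bE}{\bar{\mathbb E}}
\newcommand{\PP}{\mathbb P}
\newcommand{\G}{\mathcal G}
\newcommand{\one}{\mathbf 1}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{Convergence to the equilibrium for the periodic Lorentz gas in a container}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the two-dimensional periodic Lorentz gas with infinite horizon, enclosed by a specularly reflecting wall. The scatterers have fixed size, and the container is the dilation by a large factor $L$ of an arbitrary smooth or polygonal domain. We prove that at times of order $L^2/\log L$ the trajectory converges to a reflected Brownian motion with explicit covariance. In the limit the density therefore solves the heat equation with conormal Neumann condition, and it relaxes to equilibrium at the rate given by the Neumann spectral gap. The wall may be focusing, and the billiard need not be ergodic. The proof combines a loss of memory within $O(\log L)$ collisions with a forward-backward martingale decomposition. It needs no mixing property of the dynamics near the wall.
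\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In the model of Lorentz \cite{Lo}, a point particle travels with unit speed among fixed convex obstacles and is reflected elastically by them. The dynamics is deterministic and reversible. One would like to deduce from it that a cloud of such particles, released in a closed vessel, spreads according to the heat equation and eventually fills the vessel uniformly. We prove this for periodic obstacles with infinite horizon.

\subsection{The periodic Lorentz gas.}
Let $\mathcal O\subset\R^2$ be a $\Z^2$-periodic union of disjoint compact convex scatterers, finitely many modulo $\Z^2$, with $C^3$ boundary and positive curvature. We call the billiard in $\R^2\setminus\mathcal O$ the \emph{crystal}, and we set $\mathcal Q:=(\R^2\setminus\mathcal O)/\Z^2$. A \emph{corridor} is a maximal open strip disjoint from $\mathcal O$. It has a width $d>0$ and is parallel to a primitive vector $p\in\Z^2$. We assume throughout that there are two non-parallel corridors, as is the case for discs of any radius $r<1/2$ centred on $\Z^2$. Then the matrix
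\begin{equation}\label{defA}
A:=\frac1{\pi|\mathcal Q|}\sum_{\text{corridors mod }\Z^2}d^2\,\frac{p\otimes p}{|p|}
\end{equation}
is positive definite.

\subsubsection{The approach to equilibrium in the Boltzmann-Grad limit.}
For small random obstacles, the density of the particles obeys the linear Boltzmann equation \cite{Ga}. For small periodic obstacles it obeys a kinetic equation on a larger phase space, found by Caglioti-Golse \cite{CG} and Marklof-Str\"ombergsson \cite{MS}. Weak convergence of its solutions to equilibrium on the torus was proved in \cite{CG}. Pieroni \cite{Pi}, whose work is our starting point, obtained strong convergence, with rate $1/t$ in $L^2$ for the natural initial data. On the whole space, Marklof-T\'oth \cite{MT} proved that the limiting process converges to a Brownian motion under the scaling $\sqrt{t\log t}$. These results concern the limit equation, and they involve no wall.

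\subsubsection{Scatterers of fixed size.}
In the absence of corridors, Bunimovich-Sinai \cite{BS} proved convergence to Brownian motion in the whole plane. With corridors the correct scaling is $\sqrt{t\log t}$. This was predicted by Bleher \cite{Bl}, and proved by Sz\'asz-Varj\'u \cite{SV} and Chernov-Dolgopyat \cite{CD}. B\'alint-Bruin-Terhesiu \cite{BBT} also allow the radius to vanish slowly. These proofs use the periodicity to reduce the dynamics to a uniformly hyperbolic billiard on the torus.

\subsubsection{Further literature.}
A wall destroys this reduction. The closest earlier result is due to Dolgopyat-Sz\'asz-Varj\'u \cite{DSV}. They obtained Brownian motions with boundary conditions for the finite horizon gas in a half-strip and in a half-plane; see \cite{Sz} for related open problems. Absorbing and emitting boundaries were treated, again for finite horizon, by Dolgopyat-N\'andori \cite{DN} in tubes and by N\'andori-Teolis \cite{NT} in rectangles. We know of no published result for a reflecting wall when the horizon is infinite, except for walls along symmetry axes, which can be removed by unfolding. Nor do we know of one for a curved container, whatever the horizon.

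\subsection{Main results.}
Let $\Omega\subset\R^2$ be a bounded connected open set, bounded by finitely many disjoint simple closed curves. We assume that these curves are all of class $C^3$ (the \emph{smooth case}) or all polygonal (the \emph{polygonal case}). No convexity is required, and no relation between $\Omega$ and the lattice. For large $L$ set
\[
D:=L\Omega,\qquad \mathcal Q_L:=D\setminus\mathcal O,\qquad \Theta_L:=\frac{L^2}{\log L}.
\]
We denote by $(q(t),v(t))$ the billiard flow in $\mathcal Q_L$, with specular reflection both on the scatterers and on the wall $\partial D$. It is defined almost everywhere and preserves the uniform probability measure $\mu_L$ on $\mathcal Q_L\times\mathbb S^1$.

Let $P_t$ be the semigroup associated with the form $\int_\Omega A\nabla\phi\cdot\nabla\phi$ on $H^1(\Omega)$. Thus $\rho_t=P_t\rho_0$ is the weak solution of
\begin{equation}\label{heat}
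\partial_t\rho=\dv(A\nabla\rho)\ \text{ in }\Omega,\qquad n\cdot A\nabla\rho=0\ \text{ on }\partial\Omega,
\end{equation}
where $n$ is the normal. Let $\lambda_1>0$ be the spectral gap of this problem. By \emph{reflected Brownian motion} we mean the continuous Markov process in $\overline\Omega$ with semigroup $P_t$.

Our main result is the following.

\begin{theorem}\label{thm1}
Let $f_0$ be a probability density on $\Omega\times\mathbb S^1$. Let the initial datum be distributed on $\mathcal Q_L\times\mathbb S^1$ with density proportional to $f_0(q/L,v)$. Then for every $T>0$, as $L\to\infty$, the process
\[
X^L(t):=\frac{q(t\,\Theta_L)}{L}
\]
converges in law in $C([0,T];\overline\Omega)$ to the reflected Brownian motion with initial density $\rho_0:=\int f_0\,dv$.
\end{theorem}

In terms of the Liouville equation, this gives the hydrodynamic limit and the approach to equilibrium.

\begin{theorem}\label{thm2}
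In the setting of Theorem \ref{thm1}, let $f_t^L$ be the density of $(X^L(t),v(t\Theta_L))$ and let $\rho_t$ solve \eqref{heat}. Then $f^L\to\rho/2\pi$ against every test function in $C_c([0,\infty)\times\overline\Omega\times\mathbb S^1)$. For $\psi\in C(\overline\Omega)$ we have $\iint f^L_t\psi\to\int\rho_t\psi$, locally uniformly in $t$. In particular, if $\rho_0\in L^2(\Omega)$,
\begin{equation}\label{relax}
\lim_{L\to\infty}\left|\iint f_t^L\psi\,dx\,dv-\frac1{|\Omega|}\int_\Omega\psi\,dx\right|\le e^{-\lambda_1t}\,\|\rho_0\|_{L^2}\|\psi\|_{L^2}.
\end{equation}
\end{theorem}

For time averages, equilibrium persists at all later times.

\begin{theorem}\label{thm3}
Let $\psi\in C(\overline\Omega\times\mathbb S^1)$ have mean value $\langle\psi\rangle$. For every $T>0$,
\[
\limsup_{L\to\infty}\ \sup_{t\ge T\Theta_L}\int\left|\frac1t\int_0^t\psi\Big(\frac{q(s)}L,v(s)\Big)ds-\langle\psi\rangle\right|^2d\mu_L\le\frac{2\|\psi\|_\infty^2}{\lambda_1T}.
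\]
In particular, the infinite time average of $\psi$ tends to $\langle\psi\rangle$ in $L^2(\mu_L)$ as $L\to\infty$.
\end{theorem}

The billiard itself need not be ergodic for any $L$. Take discs centred on $\Z^2+(\frac12,\frac12)$, and let $\Omega$ be a non-circular ellipse centred at the origin, with its axes on the coordinate axes. The orbits close to the minor axis of $D$ stay forever in a corridor, and they fill a set of positive measure. Notice also that the limiting direction of reflection is $An$, which need not be normal to the wall.

For discs of radius $r$, formula \eqref{defA} gives
\[
A=\frac1{4\pi(1-\pi r^2)}\sum_{p\text{ primitive}}\frac{(1-2r|p|)_+^2}{|p|}\,I\ \sim\ \frac{I}{2\pi^2r}\qquad(r\to0).
\]
In units of length $1/r$, the trace of this matrix is the constant $1/\pi^2$ in the tail of the equilibrium state of the kinetic equation studied in \cite{CG,Pi}.

\subsubsection{Outline of the paper.}
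The proof rests on the factor $\log L$ in the time scale. During the time $\Theta_L$, an event of probability $O(L^{-2})$ per collision typically never occurs, and errors of mean size $o(L^{-2}\log L)$ per collision are negligible.

Section \ref{sec2} contains estimates on the free flights. They show that the collisions at which the wall could focus a diverging beam are events of the first kind. In Section \ref{sec3} we deduce that, away from the wall, the particle forgets its past within $K=O(\log L)$ collisions. During those collisions it moves only by $o(K)$. Hence the layer in which we do not control the dynamics has width $o(\log L)$, and it produces errors of the second kind.

Long flights that start on the wall are not negligible in this way, and their law given the past is unknown to us. In Section \ref{sec4} we read them backward in time. The current then becomes the difference of a forward and a backward martingale, so it cannot concentrate on the wall. Section \ref{sec5} derives the boundary condition from this fact and proves the three theorems.

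The forward-backward decomposition is an idea of Lyons-Zheng \cite{LZ}. It was used by Burdzy-Chen \cite{BC} to approximate reflected Brownian motion by reversible Markov chains. The use of unstable curves to produce martingales in billiards comes from the work of Chernov and Dolgopyat \cite{CD0}. Our argument does not cover finite horizon, where the factor $\log L$ is absent.

\subsection{Notations and Definitions.}
\subsubsection{Notations.}
We fix $T>0$ and always take $L$ large. The constants $C,c>0$ may depend on $\mathcal O$, $\Omega$, $T$ and on the test functions, but not on $L$. The constant $C_*$ does not depend on the test functions either.

A collision $x$ is described by the arclength $r$ on the boundary and by the angle $\varphi$ between the outgoing velocity and the normal. The curvature of the boundary is $\mathcal K$, with the convention that it is positive on the scatterers.

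\subsubsection{Definitions.}
Quantities with a bar refer to the crystal. Its collision map modulo $\Z^2$ preserves the ergodic probability measure $d\bar\nu=\cos\varphi\,dr\,d\varphi/(2|\partial\mathcal Q|)$, see \cite{CM}. We write $\bE$ for the expectation, $\bar q_j$ for the collision points in the plane, and
\[
\bar\xi_j:=\bar q_j-\bar q_{j-1},\qquad\bar\tau_j:=|\bar\xi_j|\ge\tau_{\min}>0,\qquad \ell:=\bE\bar\tau_1=\frac{\pi|\mathcal Q|}{|\partial\mathcal Q|}.
\]
We label each scatterer by a nearby point $z\in\Z^2$, in a periodic way. The change of label in the $j$-th flight is $\kappa_j$, and $|\kappa_j|$ is its maximum norm.

The collision map $F$ of the container counts also the collisions with the wall. It preserves the probability measure $\PP$ proportional to $\cos\varphi\,dr\,d\varphi$, with expectation $\E$. Let $x_k=F^kx$ have position $q_k$ and outgoing velocity $v_k$, and set $\xi_k:=q_k-q_{k-1}$ and $\tau_k:=|\xi_k|$. By reversibility, the sequences $(q_k)$ and $(q_{-k})$ have the same law. The collisions with the wall have probability $O(1/L)$.

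If $x_k$ is a collision with a scatterer, we denote its label by $z_k$. We denote by $\bar\xi_j(x_k)$ the flights of the crystal orbit through $x_k$, which ignores the wall. The two orbits agree, in both time directions, until the wall is reached. A collision with a scatterer is a pair $(z,\bar x)$, and for every $H\ge0$
\begin{equation}\label{comp}
\E\big[H(x_k);\ x_k\text{ is on a scatterer}\big]\le\frac{C_*}{L^2}\,\bE\sum_zH(z,\cdot),
\end{equation}
where the sum is over the labels for which the collision point lies in $D$. Finally,
\[
n_L:=\Theta_L/\ell,\qquad N:=\lceil Tn_L\rceil,\qquad K:=\lceil c_0\log L\rceil,
\]
where the large constant $c_0$ is fixed in Section \ref{sec3}.

\section{Properties of the free flights.}\label{sec2}

\subsection{Flights in the crystal.}
We start from some classical facts, cf. \cite{Bl,SV}.

\begin{lemma}\label{tail}
There is a finite set $\mathcal V\subset\mathbb S^1$ such that every segment with direction $v$ that avoids the interior of $\mathcal O$ has length at most $C/\alpha(v)$, where $\alpha(v):=\dist(v,\mathcal V)$. Moreover, for $R\ge1$,
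\begin{equation}\label{moments}
\begin{gathered}
\bar\nu(\bar\tau_1>R)\le CR^{-2},\qquad \bE[\bar\xi_1;\bar\tau_1\le R]=0,\\
\bE[\bar\xi_1\otimes\bar\xi_1;\bar\tau_1\le R]=2\ell A\log R+O(1).
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
Let some scatterer contain a disc of radius $r_0$, and let $\mathcal V$ consist of the directions of the primitive vectors with $|p|\le1/r_0$. A line with direction $v\notin\mathcal V$ enters a translate of this disc within a bounded distance, locally uniformly in $v$. A line at a small angle $\alpha$ from such a vector $p$ reaches a row of discs parallel to $p$ within distance $C/\alpha$, and cannot cross it. This proves the first claim.

Every sufficiently long flight crosses a corridor. If it does so at angle $\alpha$, its length is $d/\sin\alpha+O(1)$. Fix a corridor and an orientation of $p$. The rays that cross one period of its middle line, at an angle in $d\alpha$ from $p$, have flux $2|p|\sin\alpha\,d\alpha$. So the flights longer than $R$ of this type have measure
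\[
\frac{|p|d^2}{2|\partial\mathcal Q|R^2}+O(R^{-3}).
\]
Summing over corridors and orientations gives the first and third formulas in \eqref{moments}. The second follows from reversibility.
\end{proof}

Next we state the results that we take from the theory of dispersing billiards. For $C_0>0$, a \emph{$C_0$-standard curve} is a graph $\varphi=\varphi(r)$ in the collision space of the crystal that lies in one homogeneity strip and satisfies
\[
\mathcal K\le\frac{d\varphi}{dr}\le\mathcal K+\frac{\cos\varphi}{\tau_{\min}},\qquad\Big|\frac{d^2\varphi}{dr^2}\Big|\le C_0.
\]
The homogeneity strips are bounded by the lines $|\varphi|=\pi/2-j^{-2}$, for $j$ large. We write $\|h\|_{\rm Lip}$ for the sum of $\sup|h|$ and the Lipschitz constant of $h$ with respect to the maximum distance between sequences.

\begin{lemma}[\cite{Ch99,Ch06,CM,CZ,SV}]\label{known}
The following statements hold.
\begin{itemize}
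\item[(i)] For every $C_0$ there are $C,\chi>0$ and $\theta\in(0,1)$ with this property. If $m_W$ is the normalized length on a $C_0$-standard curve $W$, and $k\ge\chi(1+|\log|W||)$, then every function $h=h(\bar\xi_{k+1},\bar\xi_{k+2},\dots)$ satisfies
\[
\Big|\int h\,dm_W-\bE h\Big|\le C\theta^k\|h\|_{\rm Lip}.
\]
\item[(ii)] There are $C>0$ and $\theta\in(0,1)$ such that, for all $U,U'\subset\Z^2$,
\[
\bar\nu(\kappa_0\in U,\kappa_k\in U')\le\bar\nu(\kappa_0\in U)\,\bar\nu(\kappa_0\in U')+C\theta^{|k|}.
\]
\item[(iii)] For every $V>0$ there is $C$ such that, for integers $m\ge2$ and $1\le|k|\le V\log m$,
\[
\bar\nu\big(|\kappa_0|=m,\ |\kappa_k|>m^{4/5}\big)\le Cm^{-3-2/45}.
\]
\end{itemize}
\end{lemma}

Statement (i) is the growth lemma followed by the coupling lemma, see \cite[Chapter 7]{CM} and \cite{Ch06,CZ}; for their use with infinite horizon see also \cite{CD}. Indeed, after $k/2$ iterations $m_W$ is a proper standard family. After $k/4$ more, all but an exponentially small part of it is coupled with $\bar\nu$ along stable manifolds. From time $k$ on, the flights of coupled points are exponentially close. Statement (ii) is the exponential decay of correlations for dynamically H\"older functions. Statement (iii) is \cite[Lemma 16]{SV}, in the form recalled in \cite[Section 3]{MPT}.

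\begin{lemma}\label{pair}
Let $u_j:=\min\{\bar\tau_j/L,1\}$. Then
\begin{gather}
\varepsilon_K:=\bE\Big[\bar\tau_1\Big(1+\max_{0\le j\le3K}|\bar q_0-\bar q_{-j}|\Big)\Big]=o(K),\label{epsK}\\
\bE\Big(\sum_{j=1}^Ku_j\Big)^2\le\frac{C_*K\log L}{L^2},\qquad
\bE\Big(\sum_{j=1}^Ku_j\Big)^3+\bE\Big(\sum_{j=1}^Ku_j^2\Big)^2\le\frac{C_*K}{L^2}.\label{usums}
\end{gather}
\end{lemma}

\begin{proof}
\textbf{Step 1:} we show that, with $\gamma:=1/50$,
\begin{equation}\label{pairbound}
\sup_{k\ne0}\bE\big[(\bar\tau_0\bar\tau_k)^{1+\gamma}\big]<\infty.
\end{equation}
Fix $V$ large. For all $k\neq0$ and $R\ge2$,
\[
\bar\nu\big(R\le|\kappa_0|<2R,\ |\kappa_k|>(2R)^{4/5}\big)\le CR^{-2-2/45}.
\]
This follows from Lemma \ref{known}(iii) if $|k|\le V\log R$, and from Lemma \ref{known}(ii) and \eqref{moments} otherwise. Now $\bar\tau_j\le C(1+|\kappa_j|)$, and by symmetry we may restrict the expectation to $|\kappa_k|\le|\kappa_0|$. Splitting $|\kappa_0|$ dyadically, we bound it by
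\[
C+C\sum_{R=2,4,8,\dots}\big(R^{\frac95(1+\gamma)-2}+R^{2\gamma-2/45}\big)<\infty.
\]

\textbf{Step 2:} since $\bE\bar\xi_1=0$, the ergodic theorem shows that the variable in \eqref{epsK}, divided by $K$, tends to zero almost surely. It is at most $K^{-1}\bar\tau_1(1+\sum_{j=0}^{3K}\bar\tau_{-j})$, which is bounded in $L^{1+\gamma}$ by \eqref{pairbound}. This proves \eqref{epsK}.

\textbf{Step 3:} by \eqref{moments}, $\bE u_j^2\le CL^{-2}\log L$ and $\bE u_j^3\le CL^{-2}$. For $j\ne k$, \eqref{pairbound} gives
\[
\bE[u_ju_k]\le CL^{-2},\qquad \bE[u_j^2u_k]\le\bE[u_j^{1+\gamma}u_k]\le CL^{-2-\gamma}.
\]
Expand the powers in \eqref{usums}, and use $2u_iu_j\le u_i^2+u_j^2$ and $K=O(\log L)$.
\end{proof}

\subsection{Flights that meet the wall.}
For $\xi\in\R^2$ let
\[
D_\xi:=\{q:[q,q+\xi]\subset D\},
\]
so that $D_0=D$.

\begin{lemma}\label{geom}
For every $\xi$ and every $0\le R\le2L$, a translate of $\Z^2$ has at most $CL(1+R)$ points within distance $R$ of $\partial D_\xi$.
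\end{lemma}

\begin{proof}
Define $\Omega_\zeta$ in the same way as $D_\xi$. It suffices to cover $\partial\Omega_\zeta$ by a bounded number of Lipschitz graphs of bounded length. Cover $\partial\Omega$ by finitely many discs $B(y_i,s)$ such that in $B(y_i,4s)$ the set $\Omega$ is the epigraph of a Lipschitz function $h_i$, in suitable coordinates. If $|\zeta|\le s$, then $\partial\Omega_\zeta$ lies in the union of the discs $B(y_i,2s)$. In each of them $\Omega_\zeta$ is the epigraph of
\[
\max_{0\le t\le1}\big(h_i(\cdot+t\zeta_1)-t\zeta_2\big),
\]
which has the same Lipschitz constant. A general $\Omega_\zeta$ is either empty or the intersection of $m$ translates of $\Omega_{\zeta/m}$, with $|\zeta|/m\le s$ and $m$ bounded.
\end{proof}

\begin{definition}\label{deffoc}
In the smooth case, a collision $x_k$ with the wall is \emph{critical} if
\[
\cos\varphi_k\le C_1\,\frac{1+\tau_k}L,
\]
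where $C_1=C_1(\mathcal O,\Omega)$ is a large constant. In the polygonal case no collision is critical.
\end{definition}

In the smooth case, $D$ contains a disc of radius $cL$ tangent to the wall at any given point. So a flight from wall to wall has $\tau_k\ge cL\cos\varphi_k$. For large $C_1$, it therefore ends in a critical collision.

\begin{lemma}\label{wall}
We have
\[
\PP(\tau_1>t)\le\frac C{t^2},\qquad \PP(x_1\text{ is critical})\le\frac C{L^2},\qquad \E[\tau_1;\ q_0,q_1\in\partial D]\le\frac CL.
\]
\end{lemma}

\begin{proof}
The wall has length $O(L)$, and on it $\PP$ has density $O(L^{-2})\cos\varphi$. By Lemma \ref{tail}, from a given point of the wall, the directions that give a flight longer than $t$ have measure at most $C/t$. Such flights thus have probability at most $C/(Lt)$, and this is at most $C/t^2$ because no flight is longer than $CL$. The flights that start on a scatterer are covered by \eqref{comp} and \eqref{moments}. This proves the first bound.

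For the second bound we reverse time. Fix a point of the wall with inner normal $n$, and put $\beta(v):=v\cdot n>0$. By Lemma \ref{tail}, a critical direction satisfies $\alpha(v)\beta(v)\le C_2/L$ for some constant $C_2$. It is enough to prove
\[
\int\beta(v)\,\one\{\alpha(v)\beta(v)\le C_2/L\}\,dv\le C/L.
\]
The directions with $\beta\le2\sqrt{C_2/L}$ contribute $O(1/L)$. The remaining ones have $\alpha\le\beta/4$. If $v'\in\mathcal V$ is the point nearest to $v$, then $\beta(v)$ is comparable with $\beta(v')$, and $|v-v'|\le C/(L\beta(v'))$. Hence each $v'\in\mathcal V$ contributes $O(1/L)$.

In the smooth case, the third bound follows from the second and from $\tau_1\le CL$. In the polygonal case, consider a point of the wall at distance $R$ from the nearest vertex. A flight from it to the wall has length at least $cR$, so $\alpha(v)\le C/(1+R)$. The integral of $\tau_1\le C\min\{1/\alpha,L\}$ over these directions is at most $C\log(CL/(1+R))$. The integral of the last quantity along the wall is $O(L)$.
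\end{proof}

\section{Loss of memory in the container.}\label{sec3}

Let $\mathcal N_k$ be the event that $x_{k-K},\dots,x_k$ are all collisions with scatterers. The aim of this section is the following result.

\begin{proposition}\label{memory}
If $c_0$ is large enough, there are increasing $\sigma$-algebras $\G_k$ ($k\ge0$), events $\mathcal E_k\in\G_k$ ($k\ge K$) and an event $\Gamma$ with the following properties.
\begin{itemize}
\item[(a)] For $0\le j\le k$, the obstacle hit at $x_j$ is $\G_k$-measurable, and $(q_j,v_j)$ is within $CL^{-200}$ of a $\G_k$-measurable variable.
\item[(b)] $\PP(\Gamma^c)\le C/\log L$, and $\Gamma\cap\mathcal N_k\subset\mathcal E_k\subset\mathcal N_k$ for $K\le k\le N$.
\item[(c)] On $\mathcal E_k$, for every bounded Lipschitz function $h$,
\[
\Big|\E\big[h\big(\bar\xi_{K+1}(x_k),\dots,\bar\xi_{2K}(x_k)\big)\,\big|\,\G_k\big]-\bE h(\bar\xi_1,\dots,\bar\xi_K)\Big|\le CL^{-50}\|h\|_{\rm Lip}.
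\]
\end{itemize}
\end{proposition}

All the losses in the proof are powers of $L$, and $K$ iterations of the crystal absorb them. The exponents are chosen generously.

\begin{proof}
\textbf{Step 1:} the $\sigma$-algebras. Let $\delta:=L^{-200}$. Over each scatterer and each smooth piece of the wall, cut the collision space along the lines $r\in\delta\Z$, the lines $\varphi\in\delta\Z$, and the boundaries of the homogeneity strips. We call the resulting open rectangles \emph{boxes}.

Foliate the collision space by the curves on which the outgoing velocity is constant. Let $W_k(x)$ be the largest open arc around $x$, in its leaf, on which each of $F^0,\dots,F^k$ is smooth and takes values in a single box. These arcs form increasing measurable partitions modulo null sets, and we let $\G_k$ be the corresponding $\sigma$-algebras. Property (a) is clear. The arc $W_k$ is a parallel beam of rays, and the conditional measure on it is proportional to the width $\cos\varphi\,dr$.

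\textbf{Step 2:} the event $\Gamma$. Call \emph{corners} the vertices of $D$ and the points where the wall meets the boundary of a scatterer. There are $O(L)$ of them, since the scatterers are more curved than the wall. Call an oriented line \emph{singular} if it passes through a corner, or is tangent to the wall or to a scatterer that meets $\overline D$.

We describe lines by their angle and their signed distance from the origin. The singular lines then form $O(L^2)$ curves of length $O(L)$. The map that sends a collision to its outgoing line is locally $CL$-Lipschitz, and it sends $\cos\varphi\,dr\,d\varphi$ to the area element. The map $F$ is smooth at every collision whose line is not singular.

Let $\eta:=L^{-14}$. Say that $x$ is \emph{regular} if its line is at distance more than $\eta$ from the singular lines, and $x$ is at distance more than $L^{-204}$ from the boundary of its box.

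The $\eta$-neighbourhood of the singular lines has area $O(L^3\eta)$. The collisions with $\cos\varphi\le\sqrt\eta$ have probability $O(\eta)$. A given line carries at most $CL^2/\sqrt\eta$ of the other collisions, because along each of the $O(L^2)$ boundary curves they are $c\sqrt\eta$-separated. So the first condition fails with probability $O(L^3\sqrt\eta)=O(L^{-4})$. The second also fails with probability $O(L^{-4})$. On the box of a regular point we have
\begin{equation}\label{cos}
\cos\varphi\ge L^{-16},
\end{equation}
since $\varphi=\pm\pi/2$ gives a singular line.

Let $\Gamma$ be the event that $x_0$ and $x_1$ are collisions with scatterers, and that $x_0,\dots,x_N$ are regular and not critical. By stationarity and Lemma \ref{wall},
\[
\PP(\Gamma^c)\le C/L+CN/L^2\le C/\log L.
\]

\textbf{Step 3:} the beam never converges. Fix $x\in\Gamma$ and $k\le N$, and follow the beam $W_k(x)$ up to its $k$-th collision. Let $\sigma$ be the arclength on its orthogonal front. Let $B$ be the curvature of the front, positive for a diverging beam, and let $\varrho$ be the density of the transported measure with respect to $\sigma$. A free flight of duration $t$ acts by
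\begin{equation}\label{flight}
d\sigma\mapsto(1+tB)\,d\sigma,\qquad B\mapsto\frac B{1+tB},\qquad\varrho\mapsto\frac\varrho{1+tB}.
\end{equation}
At a collision, $|d\sigma|=\cos\varphi\,|dr|$ and $\varrho$ do not change, while
\begin{equation}\label{mirror}
B^+=B^-+\frac{2\mathcal K}{\cos\varphi},\qquad\frac{d\varphi}{dr}=\mathcal K+B^-\cos\varphi.
\end{equation}
See \cite[Chapter 3]{CM}. Initially $B=0$ and $\varrho$ is constant.

We claim that $B\ge0$ at all times. Flights, scatterers and flat walls preserve this inequality. It remains to consider a collision $x_j$ with the wall in the smooth case. Then $j\ge2$, and $x_{j-1}$ is on a scatterer because $x_j$ is not critical. By induction $B^+_{j-1}\ge2\min_{\partial\mathcal O}\mathcal K$, so $B_j^-\ge c/(1+\tau_j)$. Along the beam, $\tau_j$ and $\varphi_j$ vary by $O(\delta)$, and on the wall $|\mathcal K|\le C/L$. Hence
\[
B_j^+\ge\frac c{1+\tau_j}-\frac C{C_1(1+\tau_j)}\ge0
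\]
if $C_1$ is large enough. This proves the claim. In particular $|d\sigma|$ never decreases.

\textbf{Step 4:} polynomial bounds. Let a prime denote $d/d\sigma$. By \eqref{flight}, a flight divides $B'$ by $(1+tB)^3$, and it increases $|(\log\varrho)'|$ by at most $t|B'|$.

At a collision, the arrival time of the rays has derivative $\pm\sin\varphi$ with respect to $r$. Along a ray, $\partial_tB=-B^2$ and $\partial_t\log\varrho=-B$. Differentiating \eqref{mirror} in $r$, we therefore find
\begin{equation}\label{jumps}
\begin{gathered}
|(B^+)'|\le|(B^-)'|+\frac{C(1+B^-)^2}{\cos^3\varphi},\qquad
\Big|\frac{d^2\varphi}{dr^2}\Big|\le|(B^-)'|+C(1+B^-)^2,\\
|(\log\varrho^+)'|\le|(\log\varrho^-)'|+\frac{B^-+B^+}{\cos\varphi}.
\end{gathered}
\end{equation}
There are at most $L^2$ collisions, and each flight has length at most $CL$. Using \eqref{cos} and adding up the increments, we obtain in turn
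\[
B\le L^{20},\qquad|B'|\le L^{100},\qquad|(\log\varrho)'|\le L^{110}.
\]
Suppose that $k\ge1$ and that $x_k$ is on a scatterer. Then $F^kW_k$ is an increasing graph inside a box, so its length is at most $2\delta$. By the bounds above, the density of the transported measure with respect to length on this graph has logarithmic derivative at most $L^{120}$. Hence this measure is within $L^{-50}$ of the normalized length, in total variation.

We also need a lower bound on the length. At an end of $W_k$, for some $j\le k$, the image under $F^j$ reaches the boundary of a box or a collision whose line is singular. Since $x_j$ is regular, $|F^jW_k|\ge L^{-204}$. On every image the element of length lies between $|d\sigma|$ and $L^{40}|d\sigma|$, and $|d\sigma|$ never decreases. Therefore
\[
|F^kW_k|\ge L^{-250}.
\]

\textbf{Step 5:} conclusion. Suppose now that $x\in\Gamma\cap\mathcal N_k$. For $k-K<j\le k$ we have $0\le B_j^-\le1/\tau_{\min}$. If moreover $j<k$, then
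\[
1+\tau_{j+1}B_j^+\ge\max\{\Lambda,\ c/\cos\varphi_j\},\qquad\Lambda:=1+2\tau_{\min}\min_{\partial\mathcal O}\mathcal K>1.
\]
Thus \eqref{jumps} improves to
\[
|(B^-_{j+1})'|\le\Lambda^{-3}|(B_j^-)'|+C.
\]
Take $c_0$ so large that $\Lambda^{-3(K-1)}L^{100}\le1$. Then $F^kW_k$ is a $C_0$-standard curve, with $C_0$ depending only on $\mathcal O$.

Define $\mathcal E_k$ as the subset of $\mathcal N_k$ on which $F^kW_k$ is a $C_0$-standard curve of length at least $L^{-250}$, and the conditional law of $x_k$ is within $L^{-50}$ of the normalized length on it. This event belongs to $\G_k$, and we have proved (b). Finally, increase $c_0$ so that $K\ge\chi(1+250\log L)$ and $\theta^K\le L^{-50}$. Then (c) follows from Lemma \ref{known}(i).
\end{proof}

\section{The long time evolution of the current.}\label{sec4}

Fix a vector field $\Phi\in C_c^\infty(\R^2;\R^2)$. Its integral along the rescaled trajectory is
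\[
I_n(\Phi):=\sum_{k=0}^{n-1}a(q_k,\xi_{k+1}),\qquad a(q,\xi):=\frac1L\int_0^1\xi\cdot\Phi\Big(\frac{q+t\xi}L\Big)dt.
\]
Let $\hat\Gamma$ be the event $\Gamma$ for the reversed trajectory $(q_{N-k})_k$, and let $\Gamma_*:=\Gamma\cap\hat\Gamma$. Then $\PP(\Gamma_*)\to1$. We write $U_n\simeq U_n'$ if
\[
\E\Big[\one_{\Gamma_*}\max_{0\le n\le N}|U_n-U_n'|\Big]\to0\qquad\text{as }L\to\infty.
\]
Theorem \ref{thm1} will be deduced from the following statement.

\begin{proposition}\label{current}
There are a process $M_n=\sum_{i\ge2,\ (i+1)K\le n}\Delta_i$ and a process $\hat M$ with the same law such that
\begin{equation}\label{LZ}
I_n(\Phi)\simeq M_n-\hat M_N+\hat M_{N-n}.
\end{equation}
If the support of $\Phi$ is contained in $\Omega$, then also
\begin{equation}\label{inner}
I_n(\Phi)\simeq2M_n+\frac1{n_L}\sum_{k=0}^{n-1}\dv(A\Phi)\Big(\frac{q_k}L\Big).
\end{equation}
Here $\Delta_i$ is $\G_{(i+1)K}$-measurable, $\E[\Delta_i|\G_{(i-1)K}]=0$ and, uniformly in $i$,
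\begin{equation}\label{Delta}
\begin{gathered}
\E[\Delta_i^2|\G_{(i-1)K}]\le\frac{CK}{n_L},\qquad\E|\Delta_i|^3\le\frac{CK}{L^2},\\
\E\Delta_i^2\le\frac{C_*K}{n_L}\big(\|\Phi\|_{L^2(\Omega)}^2+o(1)\big).
\end{gathered}
\end{equation}
\end{proposition}

Thus $M$ is the sum of two martingales, one for even $i$ and one for odd $i$.

\subsection{Splitting a flight between its endpoints.}
We assign half of each flight to each of its endpoints if both lie on scatterers. If one endpoint lies on the wall, we assign the whole flight to the other. The next definition is a Lipschitz version of this rule.

\begin{definition}\label{defg}
Let $\omega(q,\xi):=\min\{1,\dist([q,q+\xi],D^c)\}$. We set
\[
g(q,\xi):=\frac1L\int_0^1\xi\cdot\Phi\Big(\frac{q+t\xi}L\Big)\Big(\omega(q,t\xi)-\frac12\omega(q,\xi)\Big)dt,\qquad b(q):=\bE\,g(q,\bar\xi_1).
\]
\end{definition}

Both $g$ and $b$ vanish for $q\notin D$, in particular on the wall. The value of $g$ does not change if the segment $[q,q+\xi]$ is shortened at its first exit from $D$. Hence $g(q_k,\xi_{k+1})=g(q_k,\bar\xi_1(x_k))$ whenever $x_k$ is on a scatterer.

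\begin{lemma}\label{kernel}
The function $g$ is Lipschitz with constant $C$. With $u:=\min\{|\xi|/L,1\}$, and for all $y,h\in\R^2$, it satisfies
\begin{gather}
|g(q,\xi)|\le C_*|\Phi(q/L)|\,u+Cu^2,\label{g1}\\
\sum_{z\in\Z^2}|g(z+y+h,\xi)-g(z+y,\xi)|\le C(1+|h|)|\xi|,\label{g2}\\
\E\big|a(q_0,\xi_1)-g(q_0,\xi_1)+g(q_1,-\xi_1)\big|\le CL^{-2}.\label{g3}
\end{gather}
If the support of $\Phi$ is contained in $\Omega$, then moreover
\begin{equation}\label{g4}
\E\big|a(q_0,\xi_1)-2g(q_0,\xi_1)\big|+\sup_q\Big|2b(q)-\frac1{n_L}\dv(A\Phi)\Big(\frac qL\Big)\Big|\le CL^{-2}.
\end{equation}
\end{lemma}

\begin{proof}
The weight in Definition \ref{defg} is Lipschitz, lies in $[0,1]$, and vanishes unless $t|\xi|\le L\operatorname{diam}\Omega$. This gives the Lipschitz bound and \eqref{g1}.

We have $\omega(q,\xi)=\min\{1,\dist(q,D_\xi^c)\}$. So $\omega(\cdot,\xi)$ equals the indicator of $D_\xi$ except within distance $1$ of $\partial D_\xi$. Let $|h|\le L$. For each $t$, a shift by $h$ changes the weight at no more than $CL(1+|h|)$ lattice points, by Lemma \ref{geom}. It changes $\Phi$ by $O(|h|/L)$ at the $O(L^2)$ points where the weight does not vanish. This proves \eqref{g2} for $|h|\le L$. For $|h|>L$ it follows from \eqref{g1}.

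Let $g^0$ be defined like $g$, with the indicator of $D_\xi$ in place of $\omega(\cdot,\xi)$. Lemma \ref{geom} gives $\sum_z|g-g^0|(z+y,\xi)\le C|\xi|$. By \eqref{comp} and reversibility, replacing $g$ by $g^0$ in \eqref{g3} costs $O(L^{-2})$. The identity
\[
a(q_0,\xi_1)=g^0(q_0,\xi_1)-g^0(q_1,-\xi_1)
\]
holds almost surely unless both endpoints lie on the wall. In that case the right-hand side vanishes and $|a|\le C\tau_1/L$. The last bound of Lemma \ref{wall} now proves \eqref{g3}.

Finally, let the support of $\Phi$ lie in $\Omega$. For small $c$ we have $2g(q,\xi)=a(q,\xi)$ whenever $|\xi|\le cL$. Longer flights have probability $O(L^{-2})$, both in the container and in the crystal, and $a$ and $g$ are bounded. It remains to average the expansion
\[
a(q,\xi)=\frac1L\,\xi\cdot\Phi\Big(\frac qL\Big)+\frac1{2L^2}\sum_{i,j}\xi^{(i)}\xi^{(j)}\partial_i\Phi^{(j)}\Big(\frac qL\Big)+O\Big(\frac{|\xi|^3}{L^3}\Big)
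\]
over $\{\bar\tau_1\le cL\}$. By \eqref{moments}, the result is $\ell L^{-2}\log L\,\dv(A\Phi)(q/L)+O(L^{-2})$.
\end{proof}

\subsection{The forward decomposition.}
Write $g_k:=g(q_k,\xi_{k+1})$.

\begin{lemma}\label{forward}
There are variables $\Delta_i$ with the properties listed in Proposition \ref{current} such that
\[
\E\Big[\one_\Gamma\max_{n\le N}\Big|\sum_{k=0}^{n-1}\big(g_k-b(q_k)\big)-M_n\Big|\Big]\to0.
\]
\end{lemma}

\begin{proof}
For $i\ge2$, the $i$-th block consists of the indices $iK\le k<(i+1)K$, and its base time is $s:=(i-1)K$. For $k$ in this block we freeze the position at the base time and ignore the wall afterwards:
\[
\tilde g_k:=\one_{\mathcal N_s}\,g\big(z_s,\bar\xi_{k-s+1}(x_s)\big),\qquad\tilde b_k:=\one_{\mathcal N_s}\,b(z_s).
\]

\textbf{Step 1:} we prove that
\begin{equation}\label{freeze}
\E|g_k-\tilde g_k|+\E|b(q_k)-\tilde b_k|\le C\varepsilon_K/L^2.
\end{equation}
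Each of the three contributions below is estimated by \eqref{comp}, which turns it into an expectation for the crystal.

Suppose first that none of $x_{s-K},\dots,x_k$ is on the wall. Then $g_k$ and $\tilde g_k$ are values of $g$ at the same flight, at two points that differ by $q_k-q_s+O(1)$. We sum over $z_s$ using \eqref{g2}. The contribution is at most
\[
CL^{-2}\,\bE\big[\bar\tau_{k+1}(1+|\bar q_k-\bar q_s|)\big]\le C\varepsilon_K/L^2.
\]

Suppose next that one of these collisions is on the wall, and consider $|g_k|$. It vanishes unless $x_k$ is on a scatterer. In that case, the backward crystal orbit of $x_k$ meets the wall within $3K$ flights. So $\dist(q_k,\partial D)\le S$, where $S$ is the largest displacement of that orbit during those flights. At most $CL(1+S)$ labels $z_k$ are compatible with this, and $|g_k|\le C|\bar\xi_1(x_k)|/L$. The contribution is again at most $C\varepsilon_K/L^2$.

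Consider finally $|\tilde g_k|$ on the same event. It vanishes unless $\mathcal N_s$ holds. Then the forward crystal orbit of $x_s$ meets the wall within $k-s$ flights. Its displacements during those flights are at most twice its largest distance from its point of index $k-s$. Counting the labels $z_s$ as before gives the same bound.

The estimate for $b$ is identical, because $|b|\le C/L$ and $b$ satisfies \eqref{g2} with $|\xi|$ replaced by $1$.

\textbf{Step 2:} the martingale differences. Summing over the $i$-th block, define
\[
Z_i:=\one_{\mathcal E_s}\sum_k\tilde g_k,\qquad\Delta_i:=\E[Z_i|\G_{s+2K}]-\E[Z_i|\G_s].
\]
The label $z_s$ is $\G_s$-measurable, and $Z_i$ involves only the crystal flights from $x_s$ with indices $K+1,\dots,2K$. Proposition \ref{memory}(c) gives
\begin{align*}
\E[Z_i|\G_s]&=\one_{\mathcal E_s}Kb(z_s)+O(L^{-40}),\\
\E[Z_i^2|\G_s]&\le\one_{\mathcal E_s}V(z_s)+O(L^{-40}),
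\end{align*}
where, by \eqref{g1} and \eqref{usums},
\[
V(z):=\bE\Big(\sum_{j=1}^Kg(z,\bar\xi_j)\Big)^2\le\one_D(z)\,\frac K{L^2}\Big(C_*|\Phi(z/L)|^2\log L+C\Big).
\]
This proves the first bound in \eqref{Delta}. Averaging over $z_s$ with \eqref{comp} produces a Riemann sum, and proves the bound on $\E\Delta_i^2$. The bound on $\E|\Delta_i|^3\le8\E|Z_i|^3$ follows from \eqref{comp} and \eqref{usums}.

By Proposition \ref{memory}(a) and the Lipschitz bound on $g$, the variable $\one_{\mathcal E_s}\sum_kg_k$ is within $L^{-40}$ of a $\G_{s+2K}$-measurable variable. By \eqref{freeze}, it is within $CK\varepsilon_K/L^2$ of $Z_i$ in $L^1$. Conditional expectation is a contraction in $L^1$, so
\[
\E\big|Z_i-\E[Z_i|\G_{s+2K}]\big|\le CK\varepsilon_K/L^2.
\]
On $\Gamma$, and for $s\le N$, the indicators of $\mathcal E_s$ and $\mathcal N_s$ coincide. Altogether,
\[
\E\Big[\one_\Gamma\Big|\sum_k\big(g_k-b(q_k)\big)-\Delta_i\Big|\Big]\le CK\varepsilon_K/L^2.
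\]

\textbf{Step 3:} summation. There are at most $N/K$ complete blocks. By \eqref{epsK} their total error is at most
\[
CN\varepsilon_K/L^2\le C\varepsilon_K/\log L\to0.
\]
The indices $k<2K$ contribute $O(K/L)$ in $L^1$. The last, incomplete, block contributes at most $CK/L+\max_i\sum_k|\tilde g_k|$, in addition to errors already bounded in \eqref{freeze}. By \eqref{comp} and \eqref{usums}, the third moment of this maximum is at most $C(N/K)(K/L^2)\to0$.
\end{proof}

\subsection{Proof of Proposition \ref{current}.}
\begin{proof}
The reversed trajectory $(q_{N-k})_k$ has the same law as $(q_k)_k$, so Lemma \ref{forward} applies to it with the same function $b$. We obtain a process $\hat M$, with the same law as $M$, such that
\[
\sum_{k=1}^n\big(g(q_k,-\xi_k)-b(q_k)\big)\simeq\hat M_N-\hat M_{N-n}.
\]
Since $N/L^2\to0$, the estimate \eqref{g3} gives
\[
I_n(\Phi)\simeq\sum_{k=0}^{n-1}g(q_k,\xi_{k+1})-\sum_{k=1}^ng(q_k,-\xi_k).
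\]
We insert the forward decomposition in the first sum and the backward one in the second. The two sums of $b$ cancel, except for $b(q_0)-b(q_n)=O(1/L)$. This proves \eqref{LZ}. Formula \eqref{inner} follows from Lemma \ref{forward} and \eqref{g4}.
\end{proof}

\section{The long time evolution of the density.}\label{sec5}

\subsection{Convergence in collision time.}
Let $Y^L$ be the path with $Y^L(k/n_L)=q_k/L$ that is linear between these times.

\begin{proposition}\label{discrete}
Under $\PP$, the triple $(v_0,\tau_1,Y^L)$ converges in law to $(v,\tau,Y)$. Here $(v,\tau)$ has the law of the direction and length of $\bar\xi_1$, and $Y$ is an independent reflected Brownian motion on $[0,T]$ with uniform initial law.
\end{proposition}

\begin{proof}
\textbf{Step 1:} tightness. Take $\Phi$ equal to a constant unit vector $e$ on $\overline\Omega$, so that $I_n(\Phi)=e\cdot(q_n-q_0)/L$. We apply the Burkholder-Rosenthal inequality \cite[Theorem 2.11]{HH} to each of the two martingales that form $M$. By \eqref{Delta}, on a window of $hn_L$ collisions, the oscillation of $M$ has third moment at most
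\[
C\big(h^{3/2}+h/\log L\big)
\]
for large $L$. We sum over $O(1/h)$ windows. The probability that one of these oscillations exceeds $\epsilon$ is at most $C\epsilon^{-3}(h^{1/2}+1/\log L)$. The same holds for $\hat M$. By \eqref{LZ}, the family $Y^L$ is tight.

Let $(v,\tau,Y)$ be the limit along a subsequence. The collisions are asymptotically equidistributed among the cells of $D$. So each $Y(t)$ is uniform on $\Omega$, and $Y(0)$ is independent of $(v,\tau)$, which has the stated law.

\textbf{Step 2:} three properties of the mean current. Fix times $s_1,\dots,s_m\le s<t\le T$ and a bounded Lipschitz function $G$, and set
\[
G_L:=G\big(v_0,\tau_1,Y^L(s_1),\dots,Y^L(s_m)\big).
\]
Let $G_\infty$ be the corresponding function of the limit. The signed measure $\E[G_\infty;Y(t')\in dx]$ has a density $\rho_{t'}$, bounded uniformly in $t'$. Put $R:=\int_s^t\rho_{t'}\,dt'$. With $k:=\lceil sn_L\rceil$ and $k':=\lceil tn_L\rceil$, define the linear functional
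\[
J_L(\Phi):=\E\big[G_L\one_{\Gamma_*}\big(I_{k'}(\Phi)-I_k(\Phi)\big)\big].
\]

First, by \eqref{LZ}, \eqref{Delta} and the orthogonality of martingale increments,
\begin{equation}\label{J1}
\limsup_{L\to\infty}|J_L(\Phi)|\le C_*\|G\|_\infty\|\Phi\|_{L^2(\Omega)}.
\end{equation}
We stress that $\Phi$ need not vanish near $\partial\Omega$.

Second, the integral of a gradient telescopes. Along the subsequence,
\begin{equation}\label{J2}
J_L(\nabla\phi)\to\int_\Omega(\rho_t-\rho_s)\,\phi\qquad\text{for }\phi\in C_c^\infty(\R^2).
\end{equation}

Third, let $\Phi$ be supported in $\Omega$. By Proposition \ref{memory}(a), $G_L$ is uniformly close to a $\G_{k+1}$-measurable variable. All the terms $\Delta_i$ of $M_{k'}-M_k$, except at most three, have zero conditional mean given $\G_{k+1}$. The exceptional terms tend to zero in $L^3$. Since $M_{k'}-M_k$ is bounded in $L^2$ and $\PP(\Gamma_*)\to1$, we get $\E[G_L\one_{\Gamma_*}(M_{k'}-M_k)]\to0$. Then \eqref{inner} gives
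\begin{equation}\label{J3}
J_L(\Phi)\to\int_\Omega R\,\dv(A\Phi)\qquad\text{for }\Phi\in C_c^\infty(\Omega;\R^2).
\end{equation}

\textbf{Step 3:} the boundary condition. By \eqref{J1} and \eqref{J3}, the distribution $A\nabla R$ belongs to $L^2(\Omega)$. Hence $R\in H^1(\Omega)$. For $\phi\in C_c^\infty(\R^2)$ and $\Phi\in C_c^\infty(\Omega;\R^2)$, we apply \eqref{J1} to $\nabla\phi-\Phi$ and obtain
\[
\Big|\int_\Omega(\rho_t-\rho_s)\,\phi+\int_\Omega A\nabla R\cdot\Phi\Big|\le C_*\|G\|_\infty\|\nabla\phi-\Phi\|_{L^2(\Omega)}.
\]
Letting $\Phi\to\nabla\phi$ in $L^2(\Omega)$, we conclude that
\begin{equation}\label{weak}
\int_\Omega(\rho_t-\rho_s)\,\phi=-\int_\Omega A\nabla R\cdot\nabla\phi.
\end{equation}
Since $\Omega$ is a Lipschitz domain, \eqref{weak} extends by density to all $\phi\in H^1(\Omega)$.

Let $\phi$ be an eigenfunction of the Neumann problem, with eigenvalue $\lambda$. Then \eqref{weak} reads
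\[
\int\rho_t\phi-\int\rho_s\phi=-\lambda\int_s^t\Big(\int\rho_{t'}\phi\Big)dt'.
\]
This holds for all $t>s$, and the eigenfunctions are complete. Hence $\rho_t=P_{t-s}\rho_s$, that is,
\[
\E\big[G_\infty\,\psi(Y(t))\big]=\E\big[G_\infty\,(P_{t-s}\psi)(Y(s))\big]
\]
for every bounded $\psi$. So $Y$ is a Markov process with semigroup $P_t$, also conditionally on $(v,\tau)$. This identifies the limit, and the whole family converges.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}.}
\begin{proof}
\textbf{Step 1:} the time change. Let $t_n:=\tau_1+\dots+\tau_n$. Since $t_n$ is increasing and $(\tau_k)$ is stationary, for each fixed $m$ we have
\[
\E\max_{n\le N}|t_n-n\ell|\le\Big(\frac Nm+1\Big)\E|t_m-m\ell|+m\ell.
\]
As $L\to\infty$, the law of the first $m$ flights tends to their law in the crystal. They are uniformly integrable by Lemma \ref{wall}. So
\[
\E|t_m-m\ell|\to\bE|\bar\tau_1+\dots+\bar\tau_m-m\ell|,
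\]
and the right-hand side is $o(m)$ by the ergodic theorem. Therefore $\max_{n\le N}|t_n-n\ell|/N\to0$ in probability. As $T$ is arbitrary, Proposition \ref{discrete} remains true with $Y^L$ replaced by $t\mapsto q(t\Theta_L)/L$.

\textbf{Step 2:} the initial datum. By approximation in $L^1$ we may assume that $f_0$ is Lipschitz. The measure $\mu_L$ is obtained by choosing $x_0$ with law $\tau_1\PP/\E\tau_1$, and then a uniform point on the first flight. The resulting shifts in space and time vanish after rescaling.

Up to an error that tends to zero in $L^1$, the initial law in the theorem thus amounts to weighting $\PP$ by a constant multiple of $\tau_1f_0(q_0/L,v_0)$. These weights are uniformly integrable. So the limit is the law of $Y$ weighted by a multiple of $\tau f_0(Y(0),v)$. Under the weight $\tau/\ell$, the direction $v$ is uniformly distributed, as it is for the crystal flow. The initial density of the limit is therefore $\int f_0\,dv$.
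\end{proof}

\subsection{Convergence to the equilibrium.}
We need one remark on the velocities. Let $\psi\in C(\overline\Omega\times\mathbb S^1)$ satisfy $\int\psi(x,v)\,dv=0$ for every $x$. Then
\begin{equation}\label{vel}
\lim_{m\to\infty}\limsup_{L\to\infty}\Big\|\frac1m\int_0^m\psi\Big(\frac{q(s)}L,v(s)\Big)ds\Big\|_{L^2(\mu_L)}=0.
\end{equation}
Indeed, for fixed $m$, all but a fraction $O(m/L)$ of the orbits follow the crystal flow up to time $m$, and $q(s)/L$ varies by at most $m/L$. So \eqref{vel} follows from the ergodicity of the crystal flow on $\mathcal Q\times\mathbb S^1$ and dominated convergence in $x$.

\subsubsection{Proof of Theorem \ref{thm2}.}
\begin{proof}
For test functions independent of $v$, the convergence follows from Theorem \ref{thm1}. The bound \eqref{relax} is then the spectral gap estimate for $P_t$.

Let $\psi(t,x,v)$ be a test function with zero average in $v$. Split the microscopic time into intervals of length $m$ and use \eqref{vel} on each of them. By stationarity and uniform continuity,
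\[
\int_0^\infty\psi\big(t,X^L(t),v(t\Theta_L)\big)\,dt\to0\qquad\text{in }L^1(\mu_L).
\]
This variable is bounded, and the densities of the initial laws with respect to $\mu_L$ are uniformly integrable. So its expectation under those laws also tends to zero.
\end{proof}

\subsubsection{Proof of Theorem \ref{thm3}.}
\begin{proof}
Write $\psi-\langle\psi\rangle=\psi_0(x)+\psi_1(x,v)$, where $\psi_1$ has zero average in $v$. By \eqref{vel} and stationarity, the time averages of $\psi_1$ tend to zero in $L^2(\mu_L)$, uniformly for $t\ge T\Theta_L$.

Let $m_L(t)$ be the $L^2(\mu_L)$ norm of the average of $\psi_0$ over $[0,t]$. By stationarity, $m_L(jt)\le m_L(t)$ for every integer $j\ge1$. It therefore suffices to consider $t=s\Theta_L$ with $s\in[T,2T]$. By Theorem \ref{thm1} with constant $f_0$, uniformly in such $s$,
\[
m_L(s\Theta_L)^2\to\frac2{s^2|\Omega|}\int_0^s(s-s')\int_\Omega\psi_0\,P_{s'}\psi_0\,dx\,ds'\le\frac{2}{\lambda_1s|\Omega|}\int_\Omega\psi_0^2\le\frac{2\|\psi\|_\infty^2}{\lambda_1T}.
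\]
This proves the estimate. It passes to the infinite time average by the mean ergodic theorem, and we then let $T\to\infty$.
\end{proof}

\end{document}
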